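# Local reductions with an optimal gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\epsilon>0$ we reduce nondeterministic time $T\ge 2^{n/\log n}$ to distinguishing satisfiable 3CNFs from those in which at most a $7/8+\epsilon$ fraction of the clauses can be satisfied. The formula has $T\log^{O(1)}T$ clauses, and the map from an index to its clause is in $\mathrm{NC}^0$. Indeed, it is a projection once $O(1)$ bits of the index are fixed. Jahanjou, Miles, and Viola obtained $\mathrm{NC}^0$ without a gap, for $T\ge2^{\Omega(n)}$.

The size remains quasilinear for every $T\ge n$. The decision-tree depth is then $O(\log(2+n/(\log T\log\log T)))$, which is optimal up to a constant factor among one-to-one reductions.

As an application, $\mathrm{NTIME}(2^n)$ has PCPs of length $2^n\mathrm{poly}(n)$ with $O(1)$ projection queries. The previous bound was $\mathrm{poly}(n)$ queries.

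## 1 Introduction and our results

Three features of a reduction from nondeterministic time $T$ to 3SAT matter in applications: the size of the formula, the cost of computing a clause from its index, and the fraction of clauses that must fail on a rejected input.

The first two are central to Williams' method for circuit lower bounds [Wil13]. Jahanjou, Miles, and Viola [JMV13] treat them together. For inputs of length $n$ and any $r\le n$, their indices have
$$\max(\log T,\,n/r)+O(\log n)+O(\log\log T)$$
bits, and each bit of a clause is a decision tree of depth $O(\log r)$ in the index. For $T\ge2^{\Omega(n)}$ this gives quasilinear size and $\mathrm{NC}^0$. The formula for a rejected input is only guaranteed to be unsatisfiable.

Reductions with a gap have been less explicit. Ben-Sasson and Viola [BV14] give a quasilinear PCP whose queries are projections of the coins, but it makes $\log^{O(1)}T$ queries. The quasilinear constant-query PCPs of Mie [Mie09] and of Bhangale, Harsha, Paradise, and Tal [BHPT20] have, respectively, a polylogarithmic-time verifier and almost rectangular queries. Neither is known to be local. Håstad [Hås01] obtained the optimal threshold $7/8+\epsilon$, and Bafna, Minzer, Vyas, and Yun [BMVY25] reached it at quasilinear size using high-dimensional expanders; see also [HR26]. Their reduction takes time polynomial in the size of the formula. So does the recent constant-query PCP of length $O(s\log s)$ for circuits of size $s$, due to Gay and Jeronimo [GJ26].

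### 1.1 Our results

We obtain quasilinear size, constant locality, and the optimal gap simultaneously. A *projection* is a map in which each output bit is a constant, an input bit, or a negated input bit. A map has *depth* $d$ if it is computed by a single decision tree of depth $d$ with projections at the leaves. Each of its output bits is then an ordinary decision tree of depth $d+1$.

**Theorem 1 (Local reductions with a gap).** *Let $M$ be a nondeterministic machine running in time $T=T(n)\ge n$, and let $\epsilon>0$ be a constant. Given $x\in\{0,1\}^n$ and $T$, one can output in time $\mathrm{poly}(n,\log T)$ a map $D:\{0,1\}^\ell\to\{0,1\}^{O(\ell)}$ listing the clauses of a 3CNF $\phi$, each on three distinct variables, such that:*

1. *If $M$ accepts $x$ then $\phi$ is satisfiable. Otherwise no assignment satisfies more than a $7/8+\epsilon$ fraction of the clauses.*
2. *$\ell=\log T+O(\log\log T)$.*
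3. *$D$ has depth $O(\log r)$, where $r=2+n/(\log T\log\log T)$.*

The constant $7/8$ is optimal, as a random assignment shows. Theorem 1 improves [JMV13] even if the gap is ignored: the size is quasilinear for all $T\ge n$, and $D$ is in $\mathrm{NC}^0$ already for $T\ge2^{n/\log n}$. In that range we also reduce the number of queries in [BV14] to a constant.

**Corollary 2.** *For $T\ge2^{n/\log n}$, every language in $\mathrm{NTIME}(T)$ has a PCP with perfect completeness, soundness error $1/2$, $\log T+O(\log\log T)$ coins, and $O(1)$ queries. Each query is a projection of the coins, and the decision is a constant-size 3CNF that does not depend on the coins.*

Item 3 is tight up to a constant factor for reductions that do not compress their input.

**Proposition 3.** *If distinct $x\in\{0,1\}^n$ yield distinct maps $D:\{0,1\}^\ell\to\{0,1\}^{O(\ell)}$, and every output bit is a decision tree of depth $d$, then $d\ge\log(n/(\ell\log\ell))-O(1)$.*

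*Proof.* Such a map is described by $O(\ell\cdot2^d\log\ell)$ bits, and there are $2^n$ maps. ∎

Some hypothesis is needed here, because if $\mathrm P=\mathrm{NP}$ and $T$ is polynomial then the reduction can decide $x$ itself. We do not optimize the power of $\log T$ in the size, which is much larger than in [GJ26].

### 1.2 Techniques

The reduction of [JMV13] breaks a complicated wire into a long chain of local steps. This destroys any gap, since one false step spoils the chain. We proceed differently, starting from a known PCP of proximity.

**Translations from small groups.** We route the PCP on the Boolean cube, in the spirit of [PS94], and check it by binary search, as in [EKKRV00]. The resulting gap is $1/\log^{O(1)}T$. Translations by a small-bias set raise it to a constant in one step. This plays the role of fault-tolerant routing in [BMVY25].

There are too many such translations for a local map. However, we show that the quadratic-character set of [AGHP92] is generated by a few orbits of $\mathrm{SL}_2(\mathbb F_p)$, acting by permutations of coordinates. Since this group is an expander, it suffices to test its generators. Small-bias orbits go back to Alon, Lubotzky, and Wigderson [ALW01], and expanders of locality one to Viola and Wigderson [VW18].

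**Lists.** Dinur's graph powering [Din07] preserves locality, but in general it cannot reach small soundness [Bog05]. The obstruction is a covering space, in which each vertex holds a short list of labels [BM24, DD24]. We therefore make every step sound against lists. On the cube we separate the lists into global tables using Gromov's cone argument [Gro10].

**The last step.** We combine powering with a variant of Håstad's test [Hås01]. A good assignment yields odd sets of local views, similar to the superpositions of [KS14]. We round these to lists by thresholding, as in [DS14].

**Organization.** §2 sets up systems of tests and the groups. §3 routes a PCP on the cube, and §4 turns it into constantly many tests. §5 wires in the input $x$, and §6 shrinks the labels. §7 proves Theorem 1 and Corollary 2.

## 2 Systems and groups

Fix an integer $L\ge1$, to be chosen in §7 as a function of $\epsilon$. Constants may depend on $L$ and on the machines, but not on $x$ or $T$. We identify $\{0,1\}^k$ with $\mathbb F_2^k$ and assume that $k$ exceeds a suitable constant. A permutation is *$d$-simple* if it and its inverse have depth $d$. Depths add under composition.

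**Definition 4.** A *system* on $\{0,1\}^k$ has a finite set of *labels* and a family of *tests* $(\sigma,p,p')$. Here $\sigma$ is a permutation of $\{0,1\}^k$, and $p,p'$ are functions on labels.

A *list table* $A$ assigns to each $z$ a nonempty set $A(z)$ of at most $L$ labels. It passes a test at $z$ if the sets $p(A(z))$ and $p'(A(\sigma z))$ are equal. Its *error* is the maximum, over tests, of the fraction of $z$ where it fails. A *solution* is a table of singletons with error $0$. The system has *gap* $\gamma$ if every list table has error more than $\gamma$.

A condition on one label is a test: take $\sigma$ to be the identity, $p$ the indicator of the condition, and $p'=1$. A system is *bounded* if it has $O(1)$ tests, and *$d$-simple* if every $\sigma$ is. It has *cost* $t$ if its labels have at most $t$ bits and a fixed machine evaluates its functions on labels in time $t$, given a parameter of $O(\log t)$ bits.

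For a function $f$ on a finite set, let $\mathrm{var}(f)=\Pr_{y,y'}[f(y)\ne f(y')]$. Then $f$ differs from its most frequent value on at most a $\mathrm{var}(f)$ fraction of points. A finite group $G$, given with $O(1)$ generators $s$, is *expanding* if every function $f$ on $G$ satisfies
$$\mathrm{var}(f)=O\big(\max_s\Pr_g[f(sg)\ne f(g)]\big).$$

**Fact 5** (Selberg; see [Lub94, Ch. 4]). *The groups $\mathrm{SL}_2(\mathbb F_p)$, with generators $\binom{1\ 1}{0\ 1},\binom{1\ 0}{1\ 1}$, are expanding. So are the subgroups of $\mathrm{SL}_2(\mathbb Z/2^i)$ generated by $\binom{1\ 2}{0\ 1},\binom{1\ 0}{2\ 1}$.*

The latter are 2-groups, and their orders are unbounded and grow by a factor of at most 8 with each $i$.

**Lemma 6.** *Let an expanding group $G$ act on the domain and the range of a function $P$. Suppose that for each generator $s$ we have $P(sz)=sP(z)$ for all but a $\delta$ fraction of $z$. Then for each $h\in G$ we have $P(hz)=hP(z)$ for all but an $O(\delta)$ fraction of $z$.*

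*Proof.* Put $P_g(z)=g^{-1}P(gz)$. Apply expansion to $g\mapsto P_g(z)$ and average over $z$. This gives $\mathbb E_{g,g'}\,\mathrm{dist}(P_g,P_{g'})=O(\delta)$ in relative Hamming distance. Since $\mathrm{dist}(P_{gh},P_{g'h})=\mathrm{dist}(P_g,P_{g'})$, the quantity $\mathbb E_g\,\mathrm{dist}(P_g,P_h)$ does not depend on $h$, so it is $O(\delta)$. By the triangle inequality, $\mathrm{dist}(P_1,P_h)=O(\delta)$. ∎

A multiset $\Delta\subseteq\mathbb F_2^k$ has *bias* $\lambda$ if $|\mathbb E_{u\in\Delta}(-1)^{\langle y,u\rangle}|\le\lambda$ for all $y\ne0$. By Parseval, every set $Z$ of density $\zeta$ then satisfies
$$\mathbb E_z\big(\Pr_{u\in\Delta}[z+u\in Z]-\zeta\big)^2\le\lambda^2.\tag{1}$$

**Lemma 7.** *For every constant $c$ one can construct in time $\mathrm{poly}(k)$ a multiset $\Delta$ of bias $k^{-c}$ and $J=O(1)$ expanding groups $G_1,\dots,G_J$ of size $\mathrm{poly}(k)$, acting on $\{0,1\}^k$ by $0$-simple permutations, with the following property. Translation by any $u\in\Delta\cup\{0,e_1,\dots,e_k\}$ has the form $g_J\cdots g_1$ with $g_j\in G_j$.*

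*Proof.* Take a prime $p$ with $k/2\le p<k$. Choose two windows of $p+1$ coordinates, each identified with $\mathbb F_p\cup\{\infty\}$, whose copies of $\mathbb F_p$ cover all $k$ coordinates. The group $G=\mathrm{SL}_2(\mathbb F_p)$ permutes each window by Möbius maps.

Translation by a fixed vector $b$ generates a group $G_b$ of order at most 2, and translation by $b\circ g$ lies in $G\,G_b\,G$. So it suffices to write each $u$ as a sum of $O(1)$ vectors $b\circ g$, with $b$ from a fixed set of size $O(1)$. Unit vectors have this form by transitivity.

Fix a window. Let $\chi(y)\in\mathbb F_2$ be 1 exactly when $y$ is a non-square in $\mathbb F_{p^3}$. For $w\in\mathbb F_{p^3}\setminus\mathbb F_p$, put $u_w(i)=\chi(i-w)$ for $i\in\mathbb F_p$, and let $u_w$ be zero elsewhere. For nonempty $Y\subseteq\mathbb F_p$, Weil's bound says that the quadratic character sum of the squarefree polynomial $\prod_{i\in Y}(i-X)$ over $\mathbb F_{p^3}$ is at most $|Y|p^{3/2}$ in absolute value. Hence the vectors $u_w$ have bias $O(p^{-1/2})$ on the coordinates $\mathbb F_p$.

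The group $\mathrm{PGL}_2(\mathbb F_p)$ acts freely on $\mathbb F_{p^3}\setminus\mathbb F_p$, because fixed points of a nontrivial Möbius map have degree at most 2. Both sets have size $p^3-p$, so the action is transitive, and $G$ has at most two orbits. Let $g=\binom{a\ b}{c'\ d}\in G$ send $w$ to its orbit representative $\beta$. From $g(i)-\beta=(i-w)/((c'i+d)(c'w+d))$ we get
$$u_w(i)=u_\beta(g(i))+\chi(c'i+d)+\chi(c'w+d)$$
at all but two points of the window. Up to a constant, the middle term is zero or a shift of the fixed vector $(\chi(i))_i$. Constants are supplied by the all-ones vector of the window, and the exceptional points by unit vectors. So $u_w$ has the required form.

Let $\Delta$ consist of the sums of $O(c)$ independent vectors $u_w$ from each window. Biases multiply, so $\Delta$ has bias $k^{-c}$. ∎

Lemmas 6 and 7 recover the local expanders of [VW18]. If the generators of the $G_j$ nearly preserve a function, then so does each translation by $\Delta$, and a Cayley graph of bias $1/2$ is an expander. For constant $k$ one can use the unit translations instead.

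**Corollary 8.** *For every $k$ there are $O(1)$ explicit $0$-simple permutations $s$ of $\{0,1\}^k$ such that $\mathrm{var}(f)=O(\max_s\Pr_z[f(sz)\ne f(z)])$ for every $f$.*

## 3 Routing on the cube

We use two further known results.

**Fact 9** ([BGHSV05, Mie09]). *Let a language of pairs $(\alpha,w)$ be in nondeterministic time $t$, and let $\delta_0>0$ be a constant. There is a nonadaptive verifier that is given $\alpha$ and $|w|$, has oracle access to $w$ and to a proof of length $t\log^{O(1)}t$, tosses $\log t+O(\log\log t)$ coins, and runs in time $\mathrm{poly}(|\alpha|,\log t)$. If $(\alpha,w)$ is in the language, some proof makes it always accept. If $w$ is $\delta_0$-far from every $w'$ with $(\alpha,w')$ in the language, it rejects every proof with probability at least $1/2$.*

**Fact 10** (e.g. [GI05], grouping symbols). *For every $\eta>0$ there is $b_0$ such that for all $b\ge b_0$ and all $N$, strings of length up to $\Omega(bN)$ can be encoded in quasilinear time by $N$ symbols of $b$ bits, so that distinct codewords agree in at most an $\eta$ fraction of the symbols.*

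Let $\mathcal W$ be a set of tables $W:\{0,1\}^k\to\{0,1\}^{\mathrm{poly}(k)}$ that is recognized in nondeterministic time $2^k\mathrm{poly}(k)$, given a parameter of $O(\log k)$ bits. For $c\in\{0,1\}^k$, the table $W^c(z)=(z+c,\,W(z+c))$ is a *named copy* of $W$. Its first component is the *name*. Tables are $\eta$-close if they differ on at most an $\eta$ fraction of $z$.

**Lemma 11.** *For every constant $\eta>0$ there are a constant $c_0$, labels of $\mathrm{poly}(k)$ bits, and a function $\mathrm{out}$ and predicate $\Psi$ computable in time $\mathrm{poly}(k)$, with the following properties. Call $z$ correct for a table $B$ of labels if $\Psi(B(z),B(z+e_1),\dots,B(z+e_k))$ holds.*

1. *For each $W\in\mathcal W$ there is $B$ with every $z$ correct and $\mathrm{out}\circ B=W^0$.*
2. *If all but a $k^{-c_0}$ fraction of $z$ are correct, then $\mathrm{out}\circ B$ is $\eta$-close to a named copy of a member of $\mathcal W$.*

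*Proof.* Suppose first that $\Psi$ may also read $z$. Encode each $W(z)$ by a binary code of constant relative distance, and let $w$ be the concatenation. Apply Fact 9 to these strings, with $\delta_0$ so small that encodings within distance $2\delta_0$ come from $\eta/2$-close tables. We may assume the verifier tosses between $k$ and $k+O(\log k)$ coins.

Position $z$ has one *slot* for each bit of its block of $w$, and one for each query made on a coin sequence beginning with $z$. Repeat slots until each position has exactly $2^\kappa=\mathrm{poly}(k)$ of them. The slots form a cube of dimension $m=k+\kappa$, ordered lexicographically. Each edge of this cube joins slots at equal or adjacent positions. An *item* is a pair (oracle address, bit). The label at $z$ contains $W(z)$ and the following data.

*Initial items.* Each slot holds an item. The predicate checks that the addresses are right, that the input slots spell the encoding of $W(z)$, and that the verifier accepts on each coin sequence beginning with $z$.

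*Routing.* Every permutation of the cube is a product of $2m-1$ stages, each swapping the endpoints of some edges in one predetermined direction [Ben65]. Each slot holds an item after each stage. The predicate checks, on each edge in the direction of the stage, that the unordered pair of items is unchanged. The honest routing sorts the items by address.

*Pivots.* For $0\le j\le m$, every subcube obtained by fixing the first $j$ bits has a pivot item, with a copy in each of its slots. The honest pivot is the last item of the left half, or the only item if $j=m$. The predicate checks that copies agree along edges of the subcube. Each slot also runs a binary search for the address of its final item, using its own copies. The search returns the bit of the first pivot with that address, and until then goes left at larger pivots and right at smaller ones. The predicate checks that the search stays in subcubes containing the slot and returns the slot's bit.

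The honest table passes all these checks.

Now suppose a $\delta$ fraction of positions are incorrect. On a cube, $\mathrm{var}(f)\le\sum_i\Pr_y[f(y)\ne f(y+e_i)]$. So all but an $O(m^2\delta)$ fraction of slots hold the most frequent copy of each of their pivots. Binary search on these most frequent copies defines one oracle string $f$, with value $0$ where the search fails. All but an $O(m^2\delta)$ fraction of final items agree with $f$.

The stages define a permutation of the slots, if we make no swap where a check fails. This permutation carries all but an $O(m\delta)$ fraction of the initial items to the end unchanged. Hence all but a $\delta\,\mathrm{poly}(k)$ fraction of positions are correct and have only initial items that agree with $f$. For $\delta$ a small enough inverse polynomial, the verifier accepts $f$ with probability more than $1/2$. Thus the input part of $f$ is $\delta_0$-close to the encoding of a member of $\mathcal W$, and the claimed table is $\eta/2$-close to that member.

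Finally, add a field $\mathrm{name}(z)$, use it in place of $z$, and check that $\mathrm{name}(z+e_i)=\mathrm{name}(z)+e_i$. The same inequality gives a $c$ with $\mathrm{name}(z)=z+c$ for all but a $k\delta$ fraction of $z$. Apply the argument above to $B$ translated by $c$. The function $\mathrm{out}$ returns the name and the $W$ field. ∎

## 4 Constantly many tests

**Theorem 12.** *For $\mathcal W$ as above and every constant $\eta>0$, one can construct in time $\mathrm{poly}(k)$ a bounded $0$-simple system on $\{0,1\}^k$ of cost $\mathrm{poly}(k)$, with a function $\mathrm{out}$ on labels and a constant $\gamma>0$, such that:*

1. *For each $W\in\mathcal W$ there is a solution $A$ with $\mathrm{out}\circ A=W^0$.*
2. *For each list table $A$ of error at most $\gamma$ there are $W_1,\dots,W_m\in\mathcal W$ and $c_1,\dots,c_m$, with $1\le m\le L$, such that $\mathrm{out}(A(z))=\{W_1^{c_1}(z),\dots,W_m^{c_m}(z)\}$ for all but an $\eta$ fraction of $z$.*

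*Proof.* Apply Lemma 11 with $\eta/2L$. Put $\theta=k^{-c_0-3}$ and take $\Delta$ from Lemma 7 with bias $\lambda=\theta^2$. We build three systems, each of cost $\mathrm{poly}(k)$. In each, the honest labels that we describe form a solution, which gives Item 1.

**Step 1: separating the lists.** Let $E=\Delta\cup\{0,e_1,\dots,e_k\}$, let $E_j$ be the set of sums of $j$ elements of $E$, and put $R=3L$. A label of $S_1$ is a function $a$ from $E_R$ to the labels of Lemma 11. The honest label at $z$ is $a(u)=B(z+u)$. One test checks $\Psi(a(0),a(e_1),\dots,a(e_k))$. For each $e\in E$, another test compares $a(e+\cdot)$ at $z$ with $a$ at $z+e$, both restricted to $E_{R-1}$.

Let $A$ be a list table with error $O(\lambda^2)$. We claim there are $m\le L$ tables $B_i$, each with an $O(k^2\theta)$ fraction of incorrect positions, such that $\{a(0):a\in A(z)\}=\{B_1(z),\dots,B_m(z)\}$ for all but an $O(k^2\theta)$ fraction of $z$.

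Let $A_j(z)$ be the set of restrictions of $A(z)$ to $E_j$, and put $n_j(z)=|A_j(z)|$. If the test for $e$ passes at $z$, then shifting by $e$ maps $A_{j+1}(z)$ onto $A_j(z+e)$. In particular $n_{j+1}(z)\ge n_j(z+e)$.

Let $m_j$ be the largest integer with $\Pr[n_j\ge m_j]\ge\theta$. These integers are nondecreasing and lie in $[1,L]$, so $m_j=m_{j+3}=:m$ for some $j\le R-3$. By (1), for all but an $O(\theta)$ fraction of $z$, at least a $\theta/2$ fraction of $u\in\Delta$ have $n_j(z+u)\ge m$. By Markov's inequality, for all but an $O(\theta)$ fraction of $z$, less than a $\theta/2$ fraction of the tests for $u\in\Delta$ fail at $z$. When both hold, $n_{j+1}(z)\ge m$. Also $\Pr[n_{j+3}>m]<\theta$.

Call $z$ *good* if $n_{j+1}(z)=n_{j+3}(z)=m$ and the tests for $\Psi,e_1,\dots,e_k$ pass at $z$. All but an $O(\theta)$ fraction of points are good. At a good point, a member of $A_{j+3}(z)$ is determined by its restriction to $E_{j+1}$.

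If $z$ and $z+e_i$ are good, shifting and then extending gives a bijection $A_{j+3}(z)\to A_{j+3}(z+e_i)$, which we call *transport*. Transporting $a$ along $e_i$ and then $e_{i'}$, through good points, gives the member that restricts to $a(e_i+e_{i'}+\cdot)$ on $E_{j+1}$. So transport commutes around good squares, and going back along an edge inverts it.

Pick a base point $z_0$ and join it to each $z$ by changing coordinates in order. For random $z_0$ and $z$, every point on the paths to $z,z+e_1,\dots,z+e_k$ is uniform. Fix $z_0$ so that all these points are good for all but an $O(k^2\theta)$ fraction of $z$.

For $a\in A_{j+3}(z_0)$, define $B_a(z)$ by transporting $a$ to $z$ and evaluating at $0$, or arbitrarily if the path is not good. The paths to $z$ and $z+e_i$ coincide until coordinate $i$, and afterwards bound a strip of squares. So when the paths are good, the function $a'$ transported to $z$ satisfies $a'(e_i)=B_a(z+e_i)$ for each $i$. Thus $z$ is correct for $B_a$. Since transport is bijective, the $m$ tables $B_a$ satisfy the claim.

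**Step 2: amplifying the gap.** A label of $S_2$ is a $\Delta\times\Delta$ array of labels of $S_1$. At $y$, the honest entry $[u,v]$ is the $S_1$ label of $y+u+v$. For each $u,u'\in\Delta$, one test compares row $u$ at $y$ with row $u'$ at $y+u+u'$, and another does the same for columns. In addition, each test of $S_1$ is applied to all entries at once.

Take a list table for $S_2$ with error $\delta\le1/20$. Let $O_z(u,v)$ be the set of entries $[u,v]$ in the list at $z+u+v$. Let $A(z)$ be the most frequent value of $O_z$. We claim that $A$ has error $O(\lambda^2)$ in $S_1$.

If $Z_{u,u'}$ is the set where a row test fails, then
$$\Pr_{u,u',v}[O_z(u,v)\ne O_z(u',v)]\le\mathbb E_{u,u'}\Pr_v[z+u+v\in Z_{u,u'}].$$
By (1) and the triangle inequality, the right side is within $\lambda$, in $L_2$ norm, of a constant that is at most $1/20$. So it exceeds $1/10$ for only an $O(\lambda^2)$ fraction of $z$. Columns are symmetric. For the remaining $z$ we have $\mathrm{var}(O_z)\le1/5$, so $A(z)$ has frequency at least $4/5$.

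Now fix a test of $S_1$, with translation $e$. By (1) again, for all but an $O(\lambda^2)$ fraction of $z$, its entrywise version fails at $z+u+v$ for at most a tenth of the pairs $(u,v)$. So for all but an $O(\lambda^2)$ fraction of $z$, some pair passes this test and has both $O_z(u,v)=A(z)$ and $O_{z+e}(u,v)=A(z+e)$. Then $A$ passes at $z$, which proves the claim.

Moreover, any two fixed values $O_z(u,v)$ and $O_z(u',v')$ agree for all but a $2\delta$ fraction of $z$. So for a fixed $u_0\in\Delta$, the set of entries $[u_0,u_0]$ at $z$ equals $A(z)$ for all but a $4\delta$ fraction of $z$.

**Step 3: testing only generators.** Every permutation in $S_2$ is a translation by a sum of at most two elements of $E$. After listing the groups of Lemma 7 twice, it has the form $g_J\cdots g_1$. A label of $S_3$ is a function $a$ from $G_1\times\dots\times G_J$ to labels of $S_2$. At $z$, the honest value $a(g_1,\dots,g_J)$ is the $S_2$ label of $g_J\cdots g_1z$.

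Put $a_j(g_j,\dots,g_J)=a(1,\dots,1,g_j,\dots,g_J)$, and let $G_j$ act by $(sa_j)(g_j,\dots)=a_j(g_js,\dots)$. For each $j$ and each generator $s$ of $G_j$, a test compares $sa_j$ at $z$ with $a_j$ at $sz$. One more test, on a single label, requires
$$p(a(1,\dots,1))=p'(a(g_1,\dots,g_J))$$
for every test $(g_J\cdots g_1,p,p')$ of $S_2$. Thus $S_3$ is bounded and $0$-simple.

Suppose a list table for $S_3$ has error $\delta$. Apply Lemma 6 to the sets of functions $a_j$, for $j=1,\dots,J$ in turn. For each fixed tuple, it shows that the entries $a(g_1,\dots,g_J)$ at $z$ and the entries $a(1,\dots,1)$ at $g_J\cdots g_1z$ form the same set, for all but an $O(\delta)$ fraction of $z$. By the last test, the entries $a(1,\dots,1)$ form a list table for $S_2$ with error $O(\delta)$.

The desired system is $S_3$. Its function $\mathrm{out}$ takes the entry $(1,\dots,1)$, then the entry $[u_0,u_0]$, then the value at $0$, and applies the function of Lemma 11. Since $O(k^2\theta)\le k^{-c_0}$, that lemma applies to each $B_i$. The exceptional fraction in Item 2 is at most $O(\gamma)+O(k^2\theta)+L\cdot\eta/2L$, which is at most $\eta$ for a small constant $\gamma$. ∎

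## 5 Fetching bits

We store $x$ in permutations of coordinates, which hold $\Omega(k\log k)$ bits each. Let $r$ be as in Theorem 1.

**Lemma 13.** *For every constant $\eta>0$ and $T\ge n$ there are $k=\log T+O(1)$, $d=O(\log r)$, and a bound $n'\ge n$ determined by $k$ and $d$, with the following property. Each string $x$ of length at most $n'$ has a $d$-simple permutation $h_x$ of $\{0,1\}^k$, and for $x\ne x'$ and all $c,c'$,*
$$\Pr_z[h_{x'}(z+c)=h_x(z)+c']\le\eta.$$
*From $x,k,d$ one computes a description of $h_x$ in time $\mathrm{poly}(n,\log T)$, and its table in time $2^k\mathrm{poly}(k)$.*

*Proof.* Fix a constant $m$ with $2^{1-m}\le\eta$. We take $d\ge2m$ even and write $z=(s,w)$ with $|s|=d$. View $s$ as a pair of elements of $\mathbb F_{2^{d/2}}$, and let $\mu(s)$ be the first $m$ bits of their product. For $c\ne0$, the difference $\mu(s+c)+\mu(s)$ is uniform.

Split $w$ into $q=\lfloor(k-d)/m\rfloor$ blocks of $m$ bits and a remainder. Let $b$ be the largest integer with $2^{m+b}\le q!$. By Fact 10, encode $x$ with $2^d$ symbols $x_s$ of $b$ bits and agreement at most $2^{-m}$. This allows $n'=\Omega(b2^d)$. Map the pair $(\mu(s),x_s)$ injectively to a permutation $\pi_{x,s}$ of the blocks, and put $h_x(s,w)=(s,\pi_{x,s}w)$.

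Write $c=(c_1,c_2)$. The permutations $\pi_{x',s+c_1}$ and $\pi_{x,s}$ coincide for at most a $2^{-m}$ fraction of $s$. This follows from the code if $c_1=0$, and from $\mu$ otherwise. When they differ, the event in the lemma prescribes the sum of two distinct blocks of $w$, which has probability $2^{-m}$.

It remains to choose $d$. Take $d=\log r+O(1)$ if this is at most $k/2$. Then $b=\Omega(k\log k)$, and $n'\ge n$ for a suitable additive constant. Otherwise $k=O(\log r)$, and we take $d=k-O(1)$ with $b\ge b_0$. Then $n'=\Omega(2^k)$, which is at least $n$ when the constant in $k=\log T+O(1)$ is large enough. ∎

Let $C(y)$ encode strings $y$ of length at most $2^k$ by $2^k$ symbols of constant size, with agreement at most $\eta$. Named copies $C(y)^c$ for distinct pairs $(c,y)$ also agree on at most an $\eta$ fraction of points.

**Theorem 14.** *Let $M$ be a nondeterministic machine running in time $T\ge n$, whose accepting paths output $J=O(1)$ strings, and let $\eta=1/(10L)$. From $x\in\{0,1\}^n$ one can construct in time $\mathrm{poly}(n,\log T)$ a bounded $O(\log r)$-simple system on $\{0,1\}^k$, where $k=\log T+O(1)$. It has cost $\mathrm{poly}(k)$, functions $\mathrm{out}_1,\dots,\mathrm{out}_J$, and a constant $\gamma>0$ such that:*

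1. *For each output $(y_1,\dots,y_J)$ of $M(x)$ there is a solution $A$ with $\mathrm{out}_j\circ A=C(y_j)^0$ for all $j$.*
2. *For each list table $A$ of error at most $\gamma$ there is a nonempty set of at most $L$ pairs $(c,y)$, each $y$ an output of $M(x)$, such that for all but an $\eta$ fraction of $z$ and all $j$, $\mathrm{out}_j(A(z))$ is the set of their values $C(y_j)^c(z)$.*

*Proof.* Let $\mathcal W$ consist of the tables $(h_{x'},C(y_1),\dots,C(y_J))$, where $|x'|\le n'$ and $M(x')$ outputs $y$ within $2^k$ steps. The parameter is $(k,d)$. Apply Theorem 12, with $\gamma\le1/10$. Add one test, with permutation $h_x$, that compares the $h$ field at $z$ with the name at $h_x(z)$. Item 1 is immediate.

For Item 2, Theorem 12 supplies triples $(c_i,x_i,y^{(i)})$, and we must show that $x_i=x$. By the added test, for at least a $1-2\eta-\gamma\ge1/2$ fraction of $z$, the value $h_{x_i}(z+c_i)$ equals $h_x(z)+c_{i'}$ for some $i'$. A single $i'$ works for a fraction at least $1/2L>\eta$. Lemma 13 gives $x_i=x$. ∎

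## 6 Shrinking the labels

Say that $S'$ *replaces* $S$ if $S'$ has a solution whenever $S$ does, and has a constant gap whenever $S$ does. Our first replacement is composition in the style of [DR06, Din07].

**Lemma 15.** *A bounded $d$-simple system on $\{0,1\}^k$ of cost $t$ can be efficiently replaced by a bounded $(d+O(1))$-simple system on $\{0,1\}^{k+O(\log t)}$ of cost $\log^{O(1)}t$.*

*Proof.* Let the tests be $(\sigma_j,p_j,p'_j)$. Apply Theorem 14 to the machine that reads the parameter, guesses a label $a$, and outputs all the values $p_j(a),p'_j(a)$. Its input has $O(\log t)$ bits and its time is $\mathrm{poly}(t)$, so $r=O(1)$. Call the resulting output functions $\mathrm{out}_j,\mathrm{out}'_j$.

The new positions are pairs $(z,u)$. The tests of Theorem 14 act on $u$. For each $j$, an *outer* test compares $\mathrm{out}_j$ at $(z,u)$ with $\mathrm{out}'_j$ at $(\sigma_jz,u)$. A solution of the old system clearly gives a solution of the new one.

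Take a new list table with error $\delta$. By Markov's inequality, for all but an $O(\delta)$ fraction of $z$, Item 2 of Theorem 14 applies to the slice at $z$, and each outer test fails for at most a quarter of the $u$. For such $z$, choose one label $a$ for each decoded pair, and let $A(z)$ be the set of these labels. Define $A$ arbitrarily elsewhere.

Suppose $z$ and $\sigma_jz$ are both of this kind. The named copies decoded on the two sides of the $j$th outer test then take the same set of values for at least half of the $u$. So each copy on either side agrees with some copy on the other side on a fraction at least $1/2L>\eta$, and therefore equals it. Hence $p_j(A(z))=p'_j(A(\sigma_jz))$, and $A$ has error $O(\delta)$. ∎

Once there are very few labels, we can afford a kind of long code.

**Lemma 16.** *A bounded $d$-simple system on $\{0,1\}^k$ with at most $N$ labels can be replaced by a bounded $d$-simple system on $\{0,1\}^{k+O(N^2)}$ with $O(1)$ labels. The construction takes time polynomial in $2^{N^2}$ and the size of the given description.*

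*Proof.* We may assume that $N$ is large. Let $\Sigma$ be the label set, and let $f_1,\dots,f_J$ list the functions $p_j,p'_j$ of the tests. Put $\eta=1/(10L^2)$. By Fact 5, take an expanding 2-group $H$ with $N\le|H|\le8N$.

*A free action.* For an involution $\iota\in H$, consider the functions $v:H\to\mathbb F_2$ with $v(h\iota)=v(h)+1$ for all $h$. They form a cube of dimension $|H|/2$. The action $(gv)(h)=v(g^{-1}h)$ on this cube is $0$-simple, and $\iota$ has no fixed point. Every nonidentity element of $H$ has a power that is an involution. So $H$ acts freely on the product $V$ of these cubes.

*Colors.* Choose a function $C(h,b)$ with constant-size range, where $h\in H$ and $b$ is a value of some $f_j$, such that
$$\Pr_g[C(gh,b)=C(gh',b')]\le\eta\quad\text{whenever }(h,b)\ne(h',b').\tag{2}$$
A random function with range of size $2/\eta$ works. Indeed, each of its values affects the event for at most two $g$, so (2) fails with probability $e^{-\Omega(N)}$ for each of the $O(N^4)$ pairs. We find $C$ by exhaustive search.

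Let $H$ act on $Y=H\times\Sigma$ by left multiplication. Give $(h,a)\in Y$ the *color* $\chi(h,a)=(C(h,f_j(a)))_{j\le J}$. There are $O(1)$ colors. Fix a constant $m$ with $2^m\ge2L$.

*The system.* Positions are triples $(z,v,U)$ with $v\in V$ and $U:Y\to\mathbb F_2^m$. The group acts by $(gU)(gy)=U(y)$. A label is a color $\kappa$ together with a *value* $t\in\mathbb F_2^m$. There are four kinds of tests.

1. For each generator $s$ of $H$, moving to $(z,sv,sU)$ preserves the value.
2. For each color $\kappa$, apply each map of Corollary 8 to the bits of $U$ on $\chi^{-1}(\kappa)$. The color is preserved, and so is the value unless the color is $\kappa$. Formally, $p=p'$ erases the value of labels with color $\kappa$.
3. For each color $\kappa$ and each $\tau\in\mathbb F_2^m$, add $\tau$ to $U$ on $\chi^{-1}(\kappa)$. The value changes by $\tau$ if the color is $\kappa$, and is otherwise preserved.
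4. For each old test, the component of the color for $p_j$ at $(z,v,U)$ equals the component for $p'_j$ at $(\sigma_jz,v,U)$.

Identify each orbit in $V$ with $H$ by choosing a base point. Given an old solution $A$, label $(z,g,U)$ by $(\chi(y),U(y))$, where $y=(g,A(z))$. This is a solution.

*Soundness.* All tests preserve the orbit of $v$. By averaging we restrict a given list table to one orbit, losing a constant factor in the error. Fix $z$, and suppose the tests of kinds 1–3 have error at most a small constant $\delta$ on its slice.

By the tests of kind 2 and Corollary 8, resampling $U$ on one color class preserves the partly erased list with probability $1-O(\delta)$. Resampling the classes one at a time, we find sets $K(g)$ of between 1 and $L$ colors such that the list at $(g,U)$ has color set $K(g)$ with probability $1-O(\delta)$. By the tests of kind 1 and Lemma 6, there is a function $F$, with values sets of size at most $L$, such that this list has value set $F(g^{-1}U)$ with probability $1-O(\delta)$.

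View $F(U)$ as an indicator vector in $\mathbb R^{2^m}$ and take its Fourier expansion. For $X\subseteq Y$, let $w(X)$ be the total squared Fourier weight of the characters that involve exactly the points of $X$. Put $I(Z)=\sum_{X\cap Z\ne\emptyset}w(X)$. Resampling $U$ on $Z$ changes $F$ by $2I(Z)$ in mean square. Adding to $U$ a fixed function supported on $Z$ changes it by at most $4I(Z)$.

Let $Z_{g,\kappa}=\{y:\chi(gy)=\kappa\}$. Resampling a class whose color is absent from the list preserves the value set with probability $1-O(\delta)$. Hence
$$\mathbb E_g\sum_{\kappa\notin K(g)}I(Z_{g,\kappa})=O(\delta).\tag{3}$$
On the other hand, for all but an $O(\delta)$ fraction of $g$,
$$I(Z_{g,\kappa})\ge1/16\quad\text{for every }\kappa\in K(g).\tag{4}$$
To see this, take $g$ for which the descriptions by $K$ and $F$, and each test of kind 3, fail for at most $1/100$ of the $U$. If $(\kappa,t)$ is in the list, adding a random $\tau$ on the class puts $t+\tau$ in the value set. This element is new with probability at least $1-L/2^m\ge1/2$. So $F$ changes with probability at least $1/4$, which gives (4).

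Call $y$ *popular* if $\chi(gy)\in K(g)$ for at least a $1-\eta$ fraction of $g$. By (3), the sets $X$ containing an unpopular point have total weight $O(\delta/\eta)<1/16$. So for $g$ as in (4), every $\kappa\in K(g)$ equals $\chi(gy)$ for a popular $y$.

By (2), two words $g\mapsto\chi(gy)$ are equal or agree on at most an $\eta$ fraction. There are at most $L$ popular words. Otherwise, since $(L+1+\binom{L+1}2)\eta<1$, some $K(g)$ would contain $L+1$ colors. Thus $K(g)$ is exactly the set of values of the popular words, for all but an $L\eta+O(\delta)\le1/9$ fraction of $g$.

Choose one point $(h,a)$ for each popular word, and let $A(z)$ consist of these labels $a$. The last two paragraphs of the proof of Lemma 15 now apply, with the tests of kind 4 as outer tests and (2) as the distance bound. They show that the error of $A$ is at most a constant times the error of the given table. ∎

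## 7 Putting it together

**Theorem 1 (restated).** *There is a $\mathrm{poly}(n,\log T)$-time reduction to 3CNFs with perfect completeness, soundness $7/8+\epsilon$, and $T\log^{O(1)}T$ clauses, whose clause map has depth $O(\log r)$.*

*Proof.* Assume $\epsilon<1/8$. Let $\xi$ be a power of 2 with $\epsilon^2/2<\xi\le\epsilon^2$. Put $\delta=\xi\epsilon^4$ and $L=\lceil4/\delta\rceil$.

**The system.** Apply Theorem 14 to $M$, with $J=0$. This gives a system on a cube of dimension $k_0=\log T+O(1)$. It has a solution if $M$ accepts $x$, and a constant gap otherwise.

Apply Lemma 15 three times. The labels now have $\mathrm{poly}(\log\log\log k_0)$ bits, so there are $N=(\log k_0)^{o(1)}$ of them. Apply Lemma 16, and add the maps of Corollary 8 as tests with $p=p'$ constant. In time $\mathrm{poly}(n,\log T)$ we obtain a bounded $O(\log r)$-simple system with $O(1)$ labels on $\{0,1\}^k$, where $k=\log T+O(\log\log T)$. It has a solution if $M$ accepts $x$, and otherwise has a constant gap $\gamma$.

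**The formula.** Let $\Gamma$ be the free group with a generator $g_j$ for each test, acting on the right by $zg_j=\sigma_j(z)$. Let $\Gamma_s$ be its ball of radius $s$. A *step* is a uniform element of the multiset consisting of the generators, their inverses, and one or more copies of $1$, padded so that its size is a power of 2.

A *view* of radius $s$ is a labeling $a$ of $\Gamma_s$ with $p_j(a(\omega))=p'_j(a(\omega g_j))$ whenever both sides are defined. Let $V_s$ be the set of these views. Fix a large constant $t$. If $V_{2t}$ is empty then there is no solution, and we output copies of the eight clauses on three variables.

Each point $z$ has a Boolean table $Q_z$ indexed by $\mathbb F_2^{V_t}$, and two Boolean tables $R_z,R'_z$ indexed by $\mathbb F_2^{V_{2t}}$. The tables are odd: complementary indices are opposite literals of one variable. A clause is generated as follows.

1. Pick a point $u$ and a product $\omega$ of $t$ steps. Put $z=u\omega$, and let $\pi:V_{2t}\to V_t$ send $a$ to $a(\omega\,\cdot)$.
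2. Pick $f\in\mathbb F_2^{V_t}$ and $y\in\mathbb F_2^{V_{2t}}$ uniformly.
3. Where $f(a)=0$, set $h(a)=1$. Where $f(a)=1$, set $h(a)=1$ with probability $\xi$, independently.
4. Output $Q_z(f)\vee R_u(y)\vee R'_u(y+h\circ\pi)$.

The index consists of $u$ and $O(1)$ further bits, which gives Item 2. The map $D$ reads those bits and then applies $t$ permutations that are $O(\log r)$-simple, which gives Item 3.

Given a solution, let each table evaluate its index at the true view. If the first literal is false then the other two differ, so every clause is satisfied.

It remains to prove soundness. Suppose an assignment falsifies less than a $1/8-\epsilon$ fraction of the clauses. We construct a list table with error at most $\gamma$.

**Odd sets of views.** Write true as $-1$. The squared Fourier coefficients $\hat R_u(\beta)^2$ form a distribution on the subsets $\beta\subseteq V_{2t}$ of odd size. For a map $\pi$ on views, let $\pi\beta$ be the set of views with an odd number of preimages in $\beta$. This set is again odd, and the operation respects composition.

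For $s\le t$, define a distribution $\nu^s_z$ on odd subsets of $V_s$ as follows. Pick a product $\omega$ of $s$ steps, draw $\beta$ from the distribution of $u=z\omega^{-1}$, and apply the map $a\mapsto a(\omega\,\cdot)|_{\Gamma_s}$. For a distribution $\nu$, define the *score* $\bar\nu(\beta)=\nu(\beta)/|\beta|$, and put
$$\Phi(\nu)=\sum_\beta\nu(\beta)\bar\nu(\beta),\qquad P_s=\mathbb E_z\,\Phi(\nu^s_z).$$
We first show that $P_t\ge\delta$.

By oddness and independence, the fraction of false clauses is $(1+\mathbb E[RR']+\mathbb E[QRR'])/8$. In each coordinate,
$$\mathbb E(-1)^f=0,\qquad\mathbb E(-1)^h=-\xi,\qquad\mathbb E(-1)^{f+h}=-(1-\xi).$$
Averaging over $y$ turns $RR'$ into $\sum_\beta\hat R_u(\beta)\hat R'_u(\beta)\chi_{\pi\beta}(h)$, where $\chi_\alpha$ is the character of $\alpha$. Since $\pi\beta\ne\emptyset$, we get $|\mathbb E[RR']|\le\xi$. Also, for $|\alpha|=j\ge1$,
$$|\mathbb E[Q_z(f)\chi_\alpha(h)]|\le\sum_{\alpha'\subseteq\alpha}|\hat Q_z(\alpha')|(1-\xi)^{|\alpha'|}\xi^{j-|\alpha'|}\le|\hat Q_z(\alpha)|(1-\xi)^j+\sqrt\xi.$$
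The last step is Cauchy–Schwarz over the proper subsets $\alpha'$. Their squared weights sum to at most $j\xi^2((1-\xi)^2+\xi^2)^{j-1}\le j\xi^2(1-\xi)^{j-1}\le\xi$.

Applying Cauchy–Schwarz once more, and using $(1-\xi)^{4j}\le1/(\xi j)$, we get
$$|\mathbb E[QRR']|\le\sqrt\xi+\Big(\mathbb E_z\sum_\alpha\nu^t_z(\alpha)\hat Q_z(\alpha)^2(1-\xi)^{2|\alpha|}\Big)^{1/2}\le\sqrt\xi+(P_t/\xi)^{1/4}.$$
Therefore $8\epsilon<2\epsilon+(P_t/\xi)^{1/4}$, and $P_t\ge\delta$.

**A stable radius.** Fix $s<t$, a point $z$, and a step $g$. Put $\nu=\nu^{s+1}_z$ and $\nu'=\nu^s_{zg^{-1}}$. Let $\rho$ be defined like $\nu$, but conditioned on the last step being $g$. Then $\nu=\mathbb E_g\,\rho$, and $\nu'$ is the image of $\rho$ under the map $\pi_g:a\mapsto a(g^{-1}\cdot)|_{\Gamma_s}$. Consequently
$$P_s-P_{s+1}=\mathbb E_{z,g}\Big[\sum_\beta\frac{(\rho(\beta)-\nu(\beta))^2}{|\beta|}+\sum_\beta\rho(\beta)\big(\bar\nu'(\pi_g\beta)-\bar\rho(\beta)\big)\Big].\tag{5}$$
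Every term is nonnegative, because $\nu'(\pi_g\beta)\ge\rho(\beta)$ and $|\pi_g\beta|\le|\beta|$. Thus $1\ge P_0\ge\dots\ge P_t\ge\delta$, and we can fix $s$ so that (5) is at most $1/t$.

Below, $o(1)$ tends to zero as $t\to\infty$, uniformly in $x$, $T$, and the assignment. For all but an $o(1)$ fraction of $(z,g)$, both sums in (5) are $o(1)$. The first sum then gives $\bar\nu(\beta)=\bar\rho(\beta)\pm o(1)$ for all $\beta$. The second has two consequences.

* If $\bar\nu(\beta)\ge\delta/4$, then $\bar\nu'(\pi_g\beta)=\bar\nu(\beta)\pm o(1)$. Moreover $|\pi_g\beta|=|\beta|$, since a drop in size would raise the score by at least $\rho(\beta)/|\beta|^2\ge\bar\rho(\beta)^2$. So $\pi_g\beta$ is the ordinary image of $\beta$, with no cancellation.
* If $\bar\nu'(\beta')\ge\delta/4$, then $\beta'=\pi_g\beta$ for some $\beta$ with $\bar\nu(\beta)=\bar\nu'(\beta')\pm o(1)$. This follows by averaging over the preimages of $\beta'$, which have total mass $\nu'(\beta')\ge\delta/4$.

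**Rounding to lists.** Pick $\theta$ uniformly from $[\delta/4,\delta/2]$, and call a set *heavy* if its score is at least $\theta$. At most $8/\delta$ sets have $\nu$-score at least $\delta/8$. So with probability $1-o(1)$, no score of $\nu$ is within the above $o(1)$ of $\theta$. In that case $\pi_g$ maps the union $\Lambda(z)$ of the heavy sets of $\nu$ onto the union of the heavy sets of $\nu'$. Fix $\theta$ so that this holds for all steps $g$, at all but an $o(1)$ fraction of $z$.

Define
$$A(z)=\{a(1):a\text{ belongs to a heavy set of }\nu^s_z\}.$$
A heavy set has size at most its probability divided by $\theta$, so $|A(z)|\le1/\theta\le L$. For all but an $o(1)$ fraction of $z$, we have $A(zg)=\{a(g):a\in\Lambda(z)\}$ for every step $g$, including $g=1$. The members of $\Lambda(z)$ are views, so at these points $p_j(A(z))=p'_j(A(\sigma_jz))$ for all $j$.

Finally we check that the lists are nonempty. Since $\Phi$ is at most the largest score and $P_s\ge\delta$, the set $A(z)$ is nonempty for at least a $\delta/2$ fraction of $z$. Each step preserves nonemptiness at all but an $o(1)$ fraction of points. By Corollary 8, all but an $o(1)$ fraction of the lists are nonempty. Fill in the others arbitrarily. The resulting list table has error $o(1)$, which is at most $\gamma$ for a large constant $t$. Hence $M$ accepts $x$. ∎

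*Proof of Corollary 2.* Here $r=O(1)$, so the tree for $D$ reads $O(1)$ bits of the index in total, and the signs of the literals depend only on those bits. The verifier picks a random index and checks the clauses obtained from all settings of those bits. This takes $O(1)$ projection queries and a fixed 3CNF. With $\epsilon=1/40$, it rejects a false claim on at least a tenth of its coin sequences.

By Corollary 8, adding neighbors to a set of density between $1/10$ and $1/2$ increases its density by a constant. So we repeat the check at all points within a constant distance of the coin sequence in that expander. The rejection probability rises to $1/2$, and the queries remain projections. ∎
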